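\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\cs{cs}
\newcommand\gcan{g_{\mathrm{can}}}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\TT{\mathbb T}
\renewcommand\SS{\mathbb S}
\newcommand\bA{\mathbb A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\SO{\mathrm{SO}}
\newcommand\SU{\mathrm{SU}}
\newcommand\lan\langle
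\newcommand\ran\rangle
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Maximal conformal classes for curl]{Instantons and maximal conformal classes\\ for the first curl eigenvalue on $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed oriented $3$-manifold, the volume-normalized first curl eigenvalue has a positive infimum in each conformal class. We study how large this infimum can be when the class varies. We prove that on $\RR P^3$, on the Poincar\'e sphere, and on every other quotient of $\SS^3$ by a nontrivial finite subgroup of $\SU(2)$, it is maximized by the round class and by no other. The same is true for the first eigenvalue of the Hodge Laplacian on coexact $1$-forms. These results follow from a general upper bound, valid for all metrics, in terms of the negative definite $4$-orbifolds that the manifold bounds. This bound also shows that the supremum can be arbitrarily small among homology spheres. The proof couples the $L^{3/2}$ inequality for the helicity to the anti-self-dual Yang--Mills equation through a nonlinear boundary condition.
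\end{abstract}

\maketitle

\section{Introduction}

Extremal problems for the eigenvalues of a closed manifold come in two stages. Optimizing at fixed volume within a conformal class produces a conformal invariant. Optimizing this quantity in the opposite direction over all conformal classes produces an invariant of the smooth manifold. This article deals with the second stage for the curl operator in dimension three. All manifolds are smooth, connected and oriented, and $-M$ stands for $M$ with the opposite orientation.

\subsection{The first curl eigenvalue in a conformal class}

On a closed Riemannian $3$-manifold $(M,g)$, the operator $\curl:=\star d$ is self-adjoint on coexact $1$-forms, and its square is the Hodge Laplacian. If $\mu_1(M,g)$ is its first positive eigenvalue, the first eigenvalue of the Hodge Laplacian on coexact $1$-forms is
\[
\lambda_1^{1,\delta}(M,g)=\min\{\mu_1(M,g),\mu_1(-M,g)\}^2\,.
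\]
The conformal invariant attached to $\mu_1$ is
\begin{equation}\label{E.Y}
Y(M,[g]):=\inf_{g'\in[g]}\mu_1(M,g')\,|M|_{g'}^{1/3}
=\inf_{\int\alpha\wedge d\alpha>0}\frac{\|d\alpha\|_{L^{3/2}}^2}{\int_M\alpha\wedge d\alpha}\,.
\end{equation}
The denominator is the helicity of $d\alpha$. To see that the two infima agree, recall that $\mu_1$ is the infimum of the same quotient with the $L^2$ norm. H\"older's inequality then gives one inequality, and the metrics $(|d\alpha|^2+\epsilon)^{1/2}g$ give the other.

Jammes~\cite{Ja} showed that the corresponding infimum for $\lambda_1^{1,\delta}$ is positive and does not exceed that of the round sphere. Enciso, Gerner and Peralta-Salas~\cite{EGP} used the $L^{3/2}$ quotient to prove that the round metrics of $\SS^3$ and $\RR P^3$ are local minimizers in their conformal classes, and asked whether they are global ones. This question, which in terms of the quotient goes back to Rivi\`ere~\cite{Ri}, was answered by Wang and Zhang. In the statement, a \emph{Hopf form} is a curl eigenform of the unit sphere $\SS^3$ with eigenvalue~$2$.

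\begin{theorem}[\cite{WZ1,WZ2}]\label{T.WZ}
One has $Y(\SS^3,[\gcan])=Y_0:=(16\pi^2)^{1/3}$. The minimizers of the quotient in~\eqref{E.Y} are the Hopf forms, up to closed forms and orientation-preserving conformal maps. Moreover, $0<Y(M,[g])\leq Y_0$ for every closed $(M,g)$.
\end{theorem}

Hopf forms have constant length and, together with zero, make up a $3$-dimensional space. The subgroup of $\SO(4)$ that fixes all of them is $\SU(2)$. If a finite group $\Gamma\subset\SO(4)$ acts freely on $\SS^3$, lifting test forms to $\SS^3$ gives
\begin{equation}\label{E.lift}
Y(\pm\SS^3/\Gamma,[\gcan])\geq Y_\Gamma:=\Big(\frac{16\pi^2}{|\Gamma|}\Big)^{1/3}\,.
\end{equation}
For the plus sign, equality holds as soon as some Hopf form is $\Gamma$-invariant.

\subsection{Maximizing over conformal classes}

We are interested in the invariant
\[
\sigma(M):=\sup_{[g]}Y(M,[g])\in(0,Y_0]\,.
\]
It is the counterpart for curl of the Friedlander--Nadirashvili invariant of the scalar Laplacian~\cite{FN,KaM} and of the Yamabe invariant. The latter was computed for $\RR P^3$ by Bray and Neves~\cite{BN}, and Schoen's conjecture on its value for spherical space forms is the subject of the recent preprints~\cite{Lo,MWYZ}. Theorem~\ref{T.WZ} gives $\sigma(\SS^3)=Y_0$. As far as we know, no manifold was known to satisfy $\sigma(M)<Y_0$.

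Our main result settles the analog of Schoen's conjecture for curl, by deciding for which spherical space forms $\sigma$ equals $Y_\Gamma$.

\begin{theorem}\label{T.main}
Let $\Gamma\subset\SO(4)$ be a nontrivial finite group acting freely on $\SS^3$, and let $M=\SS^3/\Gamma$.
\begin{enumerate}
\item If $\Gamma\subset\SU(2)$, every metric $g$ on $M$ satisfies
\[
Y(M,[g])\leq\Big(\frac{16\pi^2}{|\Gamma|}\Big)^{1/3}\,.
\]
Equality holds if and only if $(M,[g])$ is conformally equivalent, as an oriented manifold, to $(M,[\gcan])$. In particular, $\sigma(M)=Y_\Gamma$.
\item If $\Gamma\not\subset\SU(2)$, then $\sigma(M)>Y_\Gamma$.
\end{enumerate}
\end{theorem}

Thus $\sigma(\RR P^3)=2\pi^{2/3}$, and $\sigma=(2\pi^2/15)^{1/3}$ for the Poincar\'e sphere. On these manifolds the round metric is a global saddle: it minimizes within its conformal class and maximizes across classes. Together with~\eqref{E.lift}, part (i) immediately gives the following.

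\begin{corollary}
If $M=\SS^3/\Gamma$ with $\Gamma\subset\SU(2)$ finite and nontrivial, then
\[
\sup_{[g]}\,\inf_{g'\in[g]}\lambda_1^{1,\delta}(M,g')\,|M|_{g'}^{2/3}=4\Big(\frac{2\pi^2}{|\Gamma|}\Big)^{2/3}\,,
\]
and the supremum is attained only by the round class, up to diffeomorphism.
\end{corollary}

The upper bound in Theorem~\ref{T.main} has a four-dimensional origin. It is a special case of Theorem~\ref{T.gen} below, which bounds $\sigma(M)$ in terms of a negative definite orbifold with boundary $M$. Here are two further consequences.

\begin{theorem}\label{T.hom}
Let $M$ be an integral homology sphere.
\begin{enumerate}
\item Let $p,q\geq2$ be coprime and $k\geq1$. If $M$ is homology cobordant to the Brieskorn sphere $\Sigma(p,q,pqk-1)$, oriented as the link of a singularity, then
\[
\sigma(M)^3\leq\frac{4\pi^2}{pq(pqk-1)}\,.
\]
\item If $M$ bounds a smooth simply connected $4$-manifold whose intersection form is negative definite and has a summand $-E_8$, then $\sigma(M)^3\leq\frac12Y_0^3$.
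\end{enumerate}
\end{theorem}

\begin{remark}
Every homology sphere is homology cobordant to a hyperbolic one~\cite{My}, so $\sigma$ takes arbitrarily small values on hyperbolic homology spheres. The bound in (i) is sharp for $\Sigma(2,3,5)$. We do not know if it is sharp for the other Brieskorn spheres, nor do we know the value of $\sigma$ in part (ii) of Theorem~\ref{T.main}.
\end{remark}

Let us explain the idea of the proof. We need a good test form in an arbitrary conformal class. The Hopf forms themselves are useless for this purpose: their helicity does not depend on the metric, but there is no control on their norms. Instead, we regard three $1$-forms as an $\SO(3)$ connection $A$. The Chern--Simons functional of $A$ is half the sum of the three helicities plus the integral of $\det A$. Hadamard's inequality and~\eqref{E.Y} then show that this functional has a barrier of height $Y^3/2$ around the trivial connection, along a suitable nonlinear ``positive'' subspace. We impose this subspace as a boundary condition for instantons on a $4$-orbifold bounded by $M$. If no instanton reached the barrier, we would obtain a compact moduli space with exactly one reducible point, which is impossible. Hence some instanton reaches it, and the Chern--Weil formula bounds $Y^3/2$ by a characteristic number.

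The counting argument is that of Fintushel and Stern~\cite{FS1,FS2}, following Donaldson~\cite{Do}, and the characteristic numbers are those that appear in the Chern--Simons invariants of homology cobordism~\cite{Da,NST}. The boundary condition is modeled on Clarke's duality~\cite{Cl} and on the generalized Nehari manifold of indefinite problems~\cite{SW}. Gauge theory was used earlier to bound $\lambda_1^{1,\delta}$ from above by Lin~\cite{Lin}, through the Seiberg--Witten equations and in terms of the Ricci curvature. The bounds obtained here involve no curvature.

\subsection{Organization of the paper}

The Chern--Simons barrier is established in Section~\ref{S.bar}. In Section~\ref{S.gen} we prove the general upper bound and its rigidity, relying on a compactness result whose proof occupies Section~\ref{S.comp}. Theorems~\ref{T.main} and~\ref{T.hom} are derived in Section~\ref{S.app}.

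\section{Helicity and the Chern--Simons functional}\label{S.bar}

In this section we turn~\eqref{E.Y} into a lower bound for the Chern--Simons functional. In Sections~\ref{S.bar}--\ref{S.comp}, $(M,g)$ is a closed Riemannian $3$-manifold with $b_1(M)=0$, and $Y:=Y(M,[g])$. Forms take values in $\RR^3$ unless otherwise stated. We write $\lan\cdot,\cdot\ran$ for the $L^2$ pairing and $\|\cdot\|_p$ for the $L^p$ norm, and we freely use the embeddings $W^{1,3/2}\subset H^{1/2}\subset L^3$ and $L^{3/2}\subset H^{-1/2}$ on $M$.

Let $\Pi$ be the orthogonal projection onto exact $1$-forms, and extend $\curl^{-1}$ by zero on its range. The helicity $\cH(u):=\lan u,\curl^{-1}u\ran$ is continuous on $H^{-1/2}$. Minkowski's inequality gives $\sum_i\|u_i\|_{3/2}^2\leq\|u\|_{3/2}^2$, so~\eqref{E.Y} yields the sharp bound
\begin{equation}\label{E.hel}
\cH(u)\leq Y^{-1}\|u\|_{3/2}^2\qquad\text{if }\Pi u=0\,.
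\end{equation}
Likewise, by Theorem~\ref{T.WZ} and conformal invariance, $\int\beta\wedge d\beta\leq Y_0^{-1}\|d\beta\|_{3/2}^2$ for compactly supported $1$-forms $\beta$ on $\RR^3$.

\subsection{The barrier}

We identify $\mathfrak{so}(3)$ with $\RR^3$ and its cross product. A connection $A=(\alpha_1,\alpha_2,\alpha_3)$ on the trivial bundle has curvature $F_i=d\alpha_i+\alpha_j\wedge\alpha_k$, for $(i,j,k)$ cyclic, and Chern--Simons functional
\[
\cs(A):=\frac12\lan A,\curl A\ran+\int_M\det A\,,\qquad \det A:=\star(\alpha_1\wedge\alpha_2\wedge\alpha_3)\,.
\]
Put $\rho(A):=|A|/\sqrt3$ and $s(A):=\|\rho(A)\|_3$. Hadamard's inequality gives $|\det A|\leq\rho(A)^3$, with equality exactly where the $\alpha_i$ are orthogonal and have the same length.

To fix the normalization, let $\theta_i$ be an oriented orthonormal coframe of Hopf forms on $\SS^3$, so that $d\theta_i=2\theta_j\wedge\theta_k$. Then $A=-2(\theta_1,\theta_2,\theta_3)$ is the Maurer--Cartan form of $\SU(2)=\SS^3$, and $\cs(A)=8\pi^2$. Hence gauge transformations on $\SS^3$ change $\cs$ by integer multiples of $8\pi^2$.

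Given $\delta>0$, consider the invertible self-adjoint elliptic operator
\[
D:=\curl-\,\delta\,\Delta^{1/2}\Pi\,,
\]
and set $\|P\|_D^2:=\lan P,|D|P\ran$, which is equivalent to the squared $H^{1/2}$ norm. The spectral projections $\pi^\pm$ of $D$ do not depend on $\delta$. The range of $\pi^+$ is spanned by the positive curl eigenforms, and that of $\pi^-$ by the negative ones and the exact forms.

Given $\epsilon>0$, fix a smooth function $\phi$ with $0\leq\phi(r)\leq r$ and $0\leq\phi'\leq3$, which vanishes for $r\leq\epsilon$ and equals $r$ for $r\geq2\epsilon$. Define
\[
u(A):=\phi(\rho(A))\,A\,,\qquad P(A):=A-D^{-1}u(A)\,.
\]
The map $u$ is a smooth, monotone and $\SO(3)$-equivariant approximation of $A\mapsto\rho(A)A$. Since $\|u(A)\|_{3/2}^2\leq3s(A)^4$, we have
\begin{equation}\label{E.AP}
\|A\|_{H^{1/2}}\leq C\big(\|P(A)\|_D+s(A)^2\big)\,,
\end{equation}
with $C$ independent of $\epsilon$.

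\begin{theorem}\label{T.bar}
Let $0<y<Y$ and $0<\eta\leq\frac14$. If $\delta$ is small enough, and then $\epsilon$ is small enough, every $A\in H^{1/2}$ with $s(A)\leq y$ satisfies
\begin{equation}\label{E.bar}
\cs(A)\geq\big(\tfrac12-\eta\big)\big(\|P(A)\|_D^2+s(A)^3\big)-\|\pi^-P(A)\|_D^2+\cN(A)\,.
\end{equation}
Here $\cN(A)$ is the following sum of two nonnegative terms:
\[
\cN(A):=\int_M\big(\rho(A)^3+\det A\big)+\frac12\Big(y^{-1}\|u(A)\|_{3/2}^2-\lan u(A),D^{-1}u(A)\ran\Big)\,.
\]
\end{theorem}

\begin{proof}
We first claim that, for small $\delta$ and all $v\in L^{3/2}$,
\[
\lan v,D^{-1}v\ran=\cH(v)-\delta^{-1}\|\Delta^{-1/4}\Pi v\|_2^2\leq y^{-1}\|v\|_{3/2}^2\,.
\]
Otherwise, letting $\delta\to0$, we would find $v_n$ with $\|v_n\|_{3/2}=1$, $\cH(v_n)>1/y$ and $\Pi v_n\to0$ in $H^{-1/2}$. This contradicts Proposition~\ref{P.cc} below. So both terms of $\cN$ are nonnegative.

Let us drop the argument $A$ from $u,P,\rho,s$. As $A=P+D^{-1}u$,
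\[
\lan A,\curl A\ran\geq\lan A,DA\ran=\lan P,DP\ran+2\lan A,u\ran-\lan u,D^{-1}u\ran\,.
\]
Moreover $\lan A,u\ran\geq3s^3-6\epsilon\|\rho\|_2^2$ and $\|u\|_{3/2}^2\leq3s^4$. Therefore
\[
\cs(A)\geq\frac12\lan P,DP\ran+2s^3-\frac{3s^4}{2y}-6\epsilon\|\rho\|_2^2+\cN(A)\,.
\]
For $s\leq y$ we have $2s^3-\frac{3s^4}{2y}\geq\frac12s^3$, and~\eqref{E.AP} gives $\|\rho\|_2^2\leq C(\|P\|_D^2+s^3)$ with $C$ independent of $\epsilon$. Since $\lan P,DP\ran=\|P\|_D^2-2\|\pi^-P\|_D^2$, it suffices to take $6C\epsilon\leq\eta$.
\end{proof}

\subsection{Almost coexact forms}

The next proposition says that~\eqref{E.hel} survives if $\Pi u$ is only small in the weak norm $H^{-1/2}$. It is a concentration-compactness argument in the spirit of Lions~\cite{Li}; for coexact forms, compare~\cite{WZ2}. A bounded sequence in $L^{3/2}$ will be called \emph{almost coexact} if $\Pi u_n\to0$ in $H^{-1/2}$.

\begin{proposition}\label{P.cc}
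If $(u_n)$ is almost coexact and $\|u_n\|_{3/2}=1$, then $\limsup\cH(u_n)\leq1/Y$. If in addition $\cH(u_n)\to1/Y$ and $Y<Y_0$, a subsequence converges in $L^{3/2}$.
\end{proposition}

\begin{proof}
Let $S\in[1/Y,\infty)$ be the supremum of $\limsup\cH(u_n)$ over all such sequences. By a diagonal argument there are sequences with $\cH(u_n)\to S$. Take any of them; we pass to subsequences without further mention.

The kernel of $\curl^{-1}$ is $O(\operatorname{dist}^{-2})$. Splitting the integral as in~\cite{He}, we bound $|\curl^{-1}u|^2$ by a constant times the product of the maximal function of $u$ and $\sup_{x,r}r^{-1}\int_{B(x,r)}|u|$. As $\|\curl^{-1}u_n\|_3\geq S/2$, there are balls with
\[
\int_{B(x_n,r_n)}|u_n|\geq c\,r_n\,,\qquad c>0\,.
\]
If $r_n\to0$, let $U_n$ be the pullback of the $2$-form $\star u_n$ by $z\mapsto\exp_{x_n}(r_nz)$, $z\in\RR^3$, and put $Y_*:=Y_0$. This rescaling asymptotically preserves the $L^{3/2}$ norm of $2$-forms. If $r_n$ stays away from zero, put $U_n:=\star u_n$ on $M$ and $Y_*:=Y$, and ignore the conditions on $z$ below. In both cases the $L^1$ norm of $U_n$ on a fixed compact set is bounded away from zero.

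Let $V_n^k$ be the product of $U_n$ and the indicator function of $\{|z|\leq k,\ |U_n|\leq k\}$. We may assume that, for each integer $k$, $V_n^k$ converges weakly and $\|V_n^k\|_{3/2}^{3/2}\to\vartheta_k$. Let $\vartheta:=\sup_k\vartheta_k$. Choose $k_n\to\infty$ so slowly that $V_n:=V_n^{k_n}$ satisfies $\|V_n\|_{3/2}^{3/2}\to\vartheta$, and that $k_nr_n\to0$ in the first case. Then
\begin{equation}\label{E.tight}
\lim_{k\to\infty}\limsup_{n\to\infty}\|V_n-V_n^k\|_{3/2}=0\,,\qquad U_n-V_n\to0\ \text{ in }L^1_{\mathrm{loc}}\,.
\end{equation}
In particular $0<\vartheta\leq1$. Let $U$ be the weak limit of $V_n$. A fixed test $1$-form, rescaled back to $M$, gives a bounded sequence in $H^{1/2}$. Testing with exact forms, we see that $U$ is closed.

Write $u_n=v_n+w_n$, where $v_n$ corresponds to $V_n$. Given $\tau>0$, choose a smooth compactly supported $\beta$ with $\|U-d\beta\|_{3/2}\leq\tau$, and let $\beta_n$ be its rescaling to $M$. By~\eqref{E.tight}, $V_n-d\beta$ is the sum of a term of size $O(\tau)$ in $L^{3/2}$ and a weakly null sequence that is uniformly bounded and supported in a fixed ball. Rescaled back to $M$, the latter tends to zero in $H^{-1/2}$, by duality and Rellich's theorem. Hence
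\[
\limsup\|v_n-\curl\beta_n\|_{H^{-1/2}}\leq C\tau\,.
\]
As $\tau$ is arbitrary, $(v_n)$ and $(w_n)$ are almost coexact, and $\limsup\cH(v_n)\leq\|U\|_{3/2}^2/Y_*$. Furthermore,
\[
\lan w_n,\curl^{-1}\curl\beta_n\ran=\int(U_n-V_n)\wedge\beta-\lan\Pi w_n,\beta_n\ran\to0\,,
\]
so $\lan w_n,\curl^{-1}v_n\ran\to0$. Since $v_n$ and $w_n$ live on disjoint sets,
\[
S\leq Y_*^{-1}\|U\|_{3/2}^2+S(1-\vartheta)^{4/3}\,,\qquad \|U\|_{3/2}^2\leq\vartheta^{4/3}\,.
\]
But $Y_*^{-1}\leq Y^{-1}\leq S$, so $\vartheta=1$, $\|U\|_{3/2}=1$ and $S=1/Y_*=1/Y$. If $Y<Y_0$, we must be in the second case. Then $u_n$ converges weakly to a form of norm one, hence strongly.
\end{proof}

\section{Upper bounds from definite $4$-orbifolds}\label{S.gen}

In this section we state and prove the general bound for $Y$. The lemmas on the linearized problem and on reducible connections are postponed to Section~\ref{SS.lem}.

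\subsection{Statement of the bound}

Let $W$ be a compact connected oriented $4$-orbifold with $\partial W=M$. We assume that it has finitely many singular points, all interior, and write $G_x$ for the local group at $x$ and $W^\circ$ for the regular part. Bundles and connections on $W$ are meant in the orbifold sense, as in~\cite{FS2}. Complex line bundles $L$ on $W$ that are trivialized over $M$ are classified by $e:=c_1(L)$ in
\[
\Lambda:=H^2(W^\circ,M;\ZZ)\,,
\]
and $\Lambda$ carries the rational quadratic form $e^2=\int_Wc_1(L)^2$. We set
\[
E:=\RR\oplus L\,,\qquad \kappa:=-e^2/4\,.
\]
Thus $E$ is an $\SO(3)$ bundle with a frame $e_1,e_2,e_3$ over $M$, where $e_1$ spans the first summand.

Embed $W$ in a closed orbifold and extend $L$ trivially. Let $\iota(e)$ be the complex index of
\[
d^+\oplus d^*:\Omega^1\to\Omega^+\oplus\Omega^0
\]
twisted by $L$, minus the index of the untwisted operator. By excision, it does not depend on the embedding. If $W$ is a manifold, the index theorem gives $\iota(e)=-e^2$. In general, $2\iota(e)-3$ is the Fintushel--Stern invariant~\cite{FS2}.

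\begin{definition}
The pair $(W,L)$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $H_1(W^\circ,M;\ZZ)=0$ (so $\Lambda$ is torsion-free), and $\Lambda$ is negative definite.
\item[(A2)] $e$ is not the sum of two nonzero orthogonal elements of $\Lambda$.
\item[(A3)] $\iota(e)\geq2$.
\item[(A4)] $0<\kappa<1$, and $\kappa|G_x|\leq1$ at every singular point $x$. If $\kappa|G_x|=1$, then $E$ has no flat connection over $W\setminus\{x\}$ with trivial holonomy on $M$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T.gen}
Suppose that $b_1(M)=0$ and that $M$ bounds an admissible pair $(W,L)$. Then every metric $g$ on $M$ satisfies
\[
Y(M,[g])^3\leq16\pi^2\kappa\,.
\]
If equality holds, $(M,[g])$ is conformally equivalent, as an oriented manifold, to $(\SS^3/\Gamma,[\gcan])$ for some $\Gamma\subset\SU(2)$ of order $1/\kappa$.
\end{theorem}

\subsection{The moduli space}

Fix $y,\eta,\delta,\epsilon$ as in Theorem~\ref{T.bar}. Give $W$ a metric with an isometric collar $[-T,0]\times M$, where $\partial W=\{0\}\times M$ and $T\geq1$ is large enough for Lemma~\ref{L.red}.

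We consider connections $\bA$ on $E$ of class $H^3$, with curvature $F$, and denote by $A\in H^{5/2}$ the pullback to $M$, written in the given frame. The Chern--Weil and Stokes formulas give $-\frac12\int_W\sum_iF_i\wedge F_i+\cs(A)=8\pi^2\kappa$; the constant is found by evaluating on a connection on $L$. For anti-self-dual connections this reads
\begin{equation}\label{E.energy}
\frac12\|F\|_{L^2(W)}^2+\cs(A)=8\pi^2\kappa\,.
\end{equation}

Let $\cG_0$ be the group of $H^4$ automorphisms of $E$ that are the identity over $M$. It acts freely on connections. Since $d_\bA^*d_\bA$ with Dirichlet conditions is invertible, the quotient $\cB$ is a Hilbert manifold with slices $\{\bA+a:d_\bA^*a=0\}$. The boundary value $A$ is well defined on $\cB$. Automorphisms that are constant over $M$ induce an action of $\SO(3)$ on $\cB$. The formula
\[
\Psi([\bA]):=\big(F^+,\ \pi^-P(A)\big)
\]
defines a smooth equivariant section of a Hilbert bundle over $\cB$, whose fiber is $H^2(\Lambda^+\otimes E)\oplus\pi^-H^{5/2}$. Our moduli space is
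\[
\cM:=\{[\bA]\in\cB:\ \Psi([\bA])=0\,,\ s(A)\leq y\}\,.
\]
By~\eqref{E.bar} and~\eqref{E.energy}, on $\cM$ we have
\begin{equation}\label{E.key}
\big(\tfrac12-\eta\big)\big(\|P(A)\|_D^2+s(A)^3\big)+\cN(A)\leq\cs(A)\leq8\pi^2\kappa\,.
\end{equation}

\subsection{The main argument}

The bound comes from the following existence result, which relies on the compactness of $\cM$ (Theorem~\ref{T.comp}).

\begin{proposition}\label{P.reach}
There is a point of $\cM$ with $s(A)=y$.
\end{proposition}

\begin{proof}
Suppose not. Then the compact set $\cM$ is the whole zero set of $\Psi$ in the open set $\{s<y\}$. The derivative of $A\mapsto D^{-1}u(A)$ is compact on $H^{5/2}$. So, by Lemma~\ref{L.lin}, $\Psi$ is Fredholm of real index $2\iota$, where $\iota:=\iota(e)$. Fredholm maps are locally proper, so $\Psi$ is proper on a closed invariant neighborhood of $\cM$ and is bounded away from zero on its boundary. Small perturbations of locally finite rank therefore still have compact zero sets there.

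By Lemma~\ref{L.red}, $\SO(3)$ acts freely on $\cM$ except along one orbit $\cO\cong\SO(3)/\TT$, where $\TT$ is the group of rotations about $e_1$. Restrict $\Psi$ to a slice transverse to $\cO$ at the point $[\bA_0]$ given by that lemma. Its derivative is the direct sum of an isomorphism between the $\TT$-fixed subspaces and a complex linear Fredholm map between spaces on which $\TT$ acts with weight one. The latter has complex index $\iota-1\geq1$, because the tangent plane of $\cO$ has been removed.

We make this map surjective by adding a small complex linear map of finite rank, which we cut off and extend equivariantly. This perturbation vanishes at points with nontrivial stabilizer. Near $\cO$, the new zero set is equivariantly diffeomorphic to a neighborhood of the zero section in $\SO(3)\times_\TT\CC^{\iota-1}$, and it is cut out transversely. On the rest of the zero set the action is free. There we add a small generic combination of finitely many equivariant local sections that span the cokernels, and Sard's theorem makes the whole zero set a compact manifold of dimension $2\iota$.

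Remove a tubular neighborhood of $\cO$ and divide by $\SO(3)$. We obtain a principal $\SO(3)$ bundle over a compact manifold with boundary $\CC P^{\iota-2}$. Over the boundary it reduces to the Hopf circle bundle, so $w_2^{\iota-2}[\CC P^{\iota-2}]=1$ modulo~$2$. But a class that extends to a compact manifold vanishes on the fundamental class of its boundary. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.gen}]
Proposition~\ref{P.reach} and~\eqref{E.key} give $(\frac12-\eta)y^3\leq8\pi^2\kappa$. Letting $y\to Y$ and $\eta\to0$ proves the inequality.

Assume now that $Y^3=16\pi^2\kappa$. Note that $Y<Y_0$, as $\kappa<1$. Take admissible parameters with $y_n\to Y$ and $\eta_n,\delta_n,\epsilon_n\to0$. Let $A_n$ be the boundary values given by Proposition~\ref{P.reach}, and let $D_n,u_n,P_n,\cN_n$ be the associated objects. By~\eqref{E.key}, $\cN_n\to0$ and $P_n\to0$ in $H^{1/2}$; here we use that $\|\cdot\|_D$ does not depend on $\delta$ on the range of $\pi^+$. Also, $u_n-\rho(A_n)A_n\to0$ uniformly, so $\|u_n\|_{3/2}^2\to3Y^4$. The second term of $\cN_n$ then gives
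\[
\cH(u_n)-\delta_n^{-1}\|\Delta^{-1/4}\Pi u_n\|_2^2=Y^{-1}\|u_n\|_{3/2}^2+o(1)\,.
\]
Hence $(u_n)$ is almost coexact, and by Proposition~\ref{P.cc} a subsequence converges in $L^{3/2}$. It follows that $A_n$ converges in $L^3$ to some $A$ with $s(A)=Y$. Write $\rho:=\rho(A)$.

Passing to the limit in $\curl A_n=\curl P_n+u_n-\Pi u_n$, we find $\curl A=\rho A$. The first term of $\cN_n$ gives $\det A=-\rho^3$ almost everywhere. Thus, where $\rho\neq0$, the forms $-\alpha_i/\rho$ are an oriented orthonormal coframe, and so $\alpha_j\wedge\alpha_k=-\rho\star\alpha_i$ almost everywhere. Therefore $A$ is flat.

An $L^2$ flat connection on a cube is the pullback of the Maurer--Cartan form by a $W^{1,2}$ map $h$ into $\SU(2)=\SS^3$~\cite{AK}. In our case $h\in W^{1,3}$, its Jacobian is nonnegative, and $h^*\gcan=\frac14\rho^2g$. Such a map has finite distortion, so it is continuous~\cite{GHP}. Being $1$-quasiregular, it is either constant or a smooth local diffeomorphism~\cite{LS}. As $M$ is connected and $A\neq0$, we conclude that $A$ is smooth and $\rho>0$.

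The metric $\frac14\rho^2g$ therefore has a global oriented orthonormal coframe $-\alpha_i/2$ that satisfies the structure equations of the Hopf coframe. So it is the round metric on $\SS^3/\Gamma$ for some $\Gamma\subset\SU(2)$. Its volume is $Y^3/8=2\pi^2\kappa$, whence $|\Gamma|=1/\kappa$.
\end{proof}

\subsection{The linearized problem and the reducible solution}\label{SS.lem}

For a connection $\bA$ on a bundle trivialized over $M$, set
\[
\cD_\bA a:=\big(d_\bA^+a,\ d_\bA^*a,\ \pi^-(a|_M)\big)\,,
\]
where $a|_M$ is the pullback. We write $\cD_0$ for the operator on real-valued forms.

\begin{lemma}\label{L.lin}
For smooth $\bA$, this is an elliptic boundary problem: the operator
\[
\cD_\bA:H^{k+1}\to H^k\oplus H^k\oplus\pi^-H^{k+1/2}
\]
is Fredholm for all $k\geq0$, with the usual estimates and regularity. Moreover, $\cD_0$ is invertible, the operator twisted by $L$ has complex index $\iota(e)$, and the one twisted by $E$ has real index $2\iota(e)$.
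\end{lemma}

\begin{proof}
On the collar write $a=\alpha+\xi\,dt$. Up to terms of order zero and constant factors, $d^+\oplus d^*$ is $\partial_t+\mathcal L$, with $\mathcal L(\alpha,\xi)=(\curl\alpha-d\xi,-d^*\alpha)$. Prescribing the component of the boundary value in the negative spectral subspace of $\mathcal L$ is an elliptic condition~\cite{APS}. The same is true for any pseudodifferential projection that is an isomorphism from this subspace onto its range; see~\cite[Sections 17.1--17.2]{KM}. This subspace is spanned by the pairs $(\alpha,0)$, with $\alpha$ a negative curl eigenform, and $(df,\lambda f)$, with $\Delta f=\lambda^2f$ and $\lambda>0$. So $(\alpha,\xi)\mapsto\pi^-\alpha$ is such a projection.

If $\cD_0a=0$ and $\alpha=a|_M$, then $0\leq\int_M\alpha\wedge d\alpha=-\|da\|_{L^2(W)}^2$, so $da=0$ and $\alpha=0$. By (A1), $a=df$ with $f|_M=0$. Since $f$ is harmonic, $a=0$.

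To prove surjectivity, note that adding forms $df$ lets us prescribe $d^*a$ and the exact part of $\alpha$ without changing the other data. It thus suffices to consider a smooth self-dual form $\omega$ that is orthogonal to $d^+a$ whenever $a|_M$ has no component along the negative curl eigenforms, and to show that $\omega=0$. Integrating by parts, we see that $\omega$ is closed and $\omega|_M=d\beta$, with $\beta$ in the span of the negative eigenforms. Extend $\beta$ to $W$. The class of $\omega-d\beta$ in $H^2(W,M;\RR)$ has square
\[
\|\omega\|_2^2-\int_M\beta\wedge d\beta\geq\|\omega\|_2^2\,,
\]
so $\omega=0$ by (A1). The statements on indices follow by excision.
\end{proof}

\begin{lemma}\label{L.red}
If $T$ is large enough, the points of $\cM$ with nontrivial stabilizer form exactly one orbit. It contains a connection $\bA_0$ that preserves the splitting $E=\RR\oplus L$ and has stabilizer $\TT$. The derivative of $\Psi$ at $[\bA_0]$ is the restriction of $(d_{\bA_0}^+,\pi^-(\cdot|_M))$ to the slice.
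\end{lemma}

\begin{proof}
Suppose that $[\bA]\in\cM$ is fixed by a nontrivial rotation, whose axis we may take to be $e_1$. This rotation extends to a parallel automorphism of $E$. Its fixed line bundle is trivial over $M$, hence over $W^\circ$ by (A1). So there is a parallel unit section equal to $e_1$ on $M$, and a parallel splitting $E=\RR\oplus L'$ with $L'$ trivialized over $M$.

The class $e':=c_1(L')$ satisfies $e'^2=e^2$ by the Chern--Weil formula. It also satisfies $e'\equiv e$ modulo $2\Lambda$, since both reduce to the relative class $w_2(E)$. Thus $\frac12(e\pm e')$ are orthogonal elements of $\Lambda$ with sum $e$, and (A2) gives $e'=\pm e$. After a half turn about $e_2$ if necessary, and a gauge transformation in $\cG_0$, we may assume that $\bA$ is a connection on $L$.

Consider any anti-self-dual connection on $L$ with $\frac12\|F\|_2^2\leq8\pi^2\kappa$. On the collar, $B(t):=\star(F|_{\{t\}\times M})$ solves $\partial_tB=-\curl B$, and $\|B(t)\|_2^2\leq8\pi^2\kappa$ for some $t\leq1-T$. Hence
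\[
\pi^+A=\curl^{-1}e^{t\curl}\pi^+B(t)
\]
tends to zero in $C^0$ as $T\to\infty$, uniformly in the connection. We choose $T$ so that $\rho(\pi^+A)<\epsilon$ everywhere and $s(\pi^+A)<y$ for all such connections. Then $u(\pi^+A)=0$.

This applies to $\bA$, by~\eqref{E.energy} and~\eqref{E.key}. Pairing the boundary condition $\pi^-(DA-u(A))=0$ with $\pi^-A$, and using the monotonicity of $u$, we get
\[
-\|\pi^-A\|_D^2=\lan A-\pi^+A,\ u(A)-u(\pi^+A)\ran\geq0\,.
\]
So $\pi^-A=0$. Since $\cD_0$ is invertible, there is exactly one anti-self-dual connection $\bA_0$ on $L$ with $\pi^-A_0=0$, up to gauge transformations that are trivial on $M$. This proves uniqueness.

Conversely, $\cs(A_0)\geq0$, so the previous estimate applies to $\bA_0$ by~\eqref{E.energy}. Hence $[\bA_0]\in\cM$, and $u$ vanishes on a neighborhood of $A_0$, which gives the formula for the derivative. Finally, $\bA_0$ is not flat because $\kappa>0$. Its stabilizer must preserve the curvature, so it is $\TT$.
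\end{proof}

\section{Compactness of the moduli space}\label{S.comp}

The equation and the boundary condition that define $\cM$ are both critical, so the energy could concentrate on $M$. The key point of this section is that a boundary bubble would carry a total charge in $8\pi^2\ZZ$, while the barrier inequality forces that charge to be positive and less than $8\pi^2$.

We shall use the following theorems of Uhlenbeck~\cite{Uh}; see also~\cite[Section 2.3]{DK} and~\cite[Theorem A]{We}. They hold on orbifolds by working equivariantly in the local charts.
\begin{enumerate}
\item[(U1)] On a $4$-ball, a connection with $\|F\|_2^2\leq\epsilon_0$ is gauge equivalent to $d+a$ with $\|a\|_{H^1}\leq C\|F\|_2$. If it is anti-self-dual, $|F|\leq C\|F\|_2$ on a smaller ball.
\item[(U2)] On a compact manifold of dimension less than $2p$, possibly with boundary, a sequence of connections with curvature bounded in $L^p$ has a subsequence that converges weakly in $W^{1,p}$ after gauge transformations of class $W^{2,p}$.
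\end{enumerate}

\begin{theorem}\label{T.comp}
The space $\cM$ is compact.
\end{theorem}

\begin{proof}
Let $[\bA_n]\in\cM$. We pass to subsequences whenever needed.

\smallskip\noindent\emph{Step 1: Splitting the boundary values.}
By~\eqref{E.energy}, \eqref{E.key} and~\eqref{E.AP}, $F_n$ is bounded in $L^2(W)$ and $A_n$ is bounded in $H^{1/2}$. So $A_n\to A$ weakly in $H^{1/2}$ and almost everywhere. The limit satisfies $\pi^-P(A)=0$ and $s(A)\leq y$, hence $\cs(A)\geq0$ by~\eqref{E.bar}.

Let $R_n:=A_n-A$. Since $|u(A+R)-u(R)|\leq C|A|(|A|+|R|)$, Vitali's theorem and the Brezis--Lieb lemma~\cite{BL} give
\begin{gather*}
u(A_n)-u(A)-u(R_n)\to0\ \text{ in }L^{3/2}\,,\\
s(A_n)^3=s(A)^3+s(R_n)^3+o(1)\,.
\end{gather*}
Therefore $\pi^-P(R_n)\to0$ in $H^{1/2}$, and $s(R_n)\leq y$ for large $n$ (this is trivial if $A=0$). The mixed terms in $\cs(A+R_n)$ tend to zero by weak convergence. Applying~\eqref{E.bar} and~\eqref{E.AP} to $R_n$, we conclude that
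\begin{equation}\label{E.c}
c:=\lim\cs(A_n)-\cs(A)=\lim\cs(R_n)\geq0\,,
\end{equation}
and that $c=0$ only if $A_n\to A$ in $H^{1/2}$.

\smallskip\noindent\emph{Step 2: Quantization.}
After a gauge transformation in $\cG_0$, the normal component of $\bA_n$ vanishes along $M$. Extend $\bA_n$ to $W\cup([0,1]\times M)$ by $e^{-t\sqrt\Delta}A_n$. The extended connections are continuous and piecewise $H^3$. On the new collar they are bounded in $H^1$, so their curvatures, still denoted by $F_n$, are bounded in $L^2$. Let $\nu$ and $\mu$ be the weak limits of the measures
\[
|F_n|^2\,dV\qquad\text{and}\qquad\mu_n:=-\frac12\sum_iF_{n,i}\wedge F_{n,i}\,.
\]

On a ball of $\nu$-mass less than $\epsilon_0$, (U1) gives gauges in which the connections converge weakly in $H^1$. Their Chern--Simons $3$-forms then converge as distributions. Thus $\mu$ is, on this ball, the Chern--Weil form of an $H^1$ connection, which is integrable. Hence the singular part of $\mu$ along $M$ consists of finitely many atoms.

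We claim that, at every point $x$ of $W$,
\begin{equation}\label{E.quant}
|G_x|\,\mu(\{x\})\in8\pi^2\ZZ\,.
\end{equation}
We work in a uniformizing chart, where masses are multiplied by $|G_x|$. The $\nu$-mass of the closed annulus of radii $r$ and $2r$ tends to zero with $r$. So there are radii $r_n\in(r,2r)$ such that the restriction of $\bA_n$ to $\partial B(x,r_n)$, rescaled to the unit sphere, has curvature that tends to zero in $L^2$ when first $n\to\infty$ and then $r\to0$. By (U2) in dimension three, and since flat connections on $\SS^3$ are trivial, the distance from its Chern--Simons functional to $8\pi^2\ZZ$ tends to zero. By Stokes' theorem the same holds for $\mu_n(B(x,r_n))$. This quantity tends to the mass of the atom, and~\eqref{E.quant} follows.

In particular, $\mu(M)\in8\pi^2\ZZ$. On the other hand, Stokes' theorem gives
\[
\mu_n([-\tau,\tau]\times M)=\frac12\int_{[-\tau,0]\times M}|F_n|^2+\cs(A_n)-\cs\big(e^{-\tau\sqrt\Delta}A_n\big)\,.
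\]
Letting $n\to\infty$ and then $\tau\to0$, we find
\[
\mu(M)=m+c\,,\qquad m:=\lim_{\tau\to0}\lim_{n\to\infty}\frac12\int_{[-\tau,0]\times M}|F_n|^2\,.
\]
By~\eqref{E.c} and~\eqref{E.energy}, $0\leq m+c\leq8\pi^2\kappa-\cs(A)<8\pi^2$. Therefore $m=c=0$. That is, no energy accumulates at the boundary, and $A_n\to A$ in $H^{1/2}$.

\smallskip\noindent\emph{Step 3: A subcritical bound near the boundary.}
On the collar let $B_n(t):=\star(F_n|_{\{t\}\times M})$, and let $d_{A_n}$ act along the slices. Anti-self-duality and the Bianchi identity give
\[
\nabla_tB_n+\star d_{A_n}B_n=0\,,\qquad d_{A_n}^*B_n=0\,.
\]
Put $\psi_n:=\chi(t)B_n$, where $\chi$ equals $1$ near $t=0$ and vanishes for $t\leq-\tau$. Then $\nabla_t\psi_n+\star d_{A_n}\psi_n=\chi'B_n$. We square this equation and integrate. The cross term is $\frac d{dt}\lan\psi_n,\star d_{A_n}\psi_n\ran$, up to an error $O(\int_M|F_n||\psi_n|^2)$. Together with the Weitzenb\"ock formula on the slices, this yields
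\[
\|\nabla_{\bA_n}\psi_n\|_2^2+Q_n\leq C_\tau+C\|F_n\|_{L^2([-\tau,0]\times M)}\|\psi_n\|_4^2\,,
\]
where $Q_n:=\lan B_n,\star d_{A_n}B_n\ran|_{t=0}$. By the Kato and Sobolev inequalities, $\|\psi_n\|_4^2\leq C(\|\nabla_{\bA_n}\psi_n\|_2^2+\|\psi_n\|_2^2)$, with $C$ independent of $\tau\leq1$. Since $m=0$, we can fix $\tau$ so that, for large $n$,
\begin{equation}\label{E.boch}
\frac12\|\nabla_{\bA_n}\psi_n\|_2^2+Q_n\leq C\,.
\end{equation}

We claim that $X_n:=\|A_n\|_{H^{3/2}}$ is bounded. Suppose that $X_n\to\infty$. Let $\varepsilon_K$ be the supremum over $n$ of the $L^3$ norm of $A_n$ on $\{|A_n|>K\}$. Since $A_n$ converges in $L^3$, $\varepsilon_K\to0$ as $K\to\infty$. By interpolation,
\[
\big\||A_n||\nabla A_n|\big\|_{3/2}\leq\varepsilon_K\|\nabla A_n\|_3+K\|\nabla A_n\|_{3/2}\leq C\varepsilon_KX_n+CKX_n^{1/2}\,.
\]
Hence $u(A_n)$ and $A_n\wedge A_n$ are $o(X_n)$ in $W^{1,3/2}\subset H^{1/2}$. The boundary condition $\pi^-A_n=D^{-1}\pi^-u(A_n)$ then shows that $\pi^-A_n=o(X_n)$ in $H^{3/2}$. So, at $t=0$,
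\[
B_n=\curl\pi^+A_n+o(X_n)\quad\text{in }H^{1/2}\,.
\]
Similarly, as $\|B_n\|_3\leq CX_n$ and $\|B_n\|_2^2\leq CX_n$,
\[
\int_M|A_n||B_n|^2\leq C\varepsilon_KX_n^2+CKX_n\,,
\]
so this integral is $o(X_n^2)$. We conclude that
\[
Q_n=\lan\pi^+A_n,\curl^3\pi^+A_n\ran+o(X_n^2)\geq c'X_n^2
\]
for some $c'>0$. This contradicts~\eqref{E.boch} and proves the claim. It follows that $Q_n$ is bounded, and~\eqref{E.boch} now bounds $F_n$ in $L^4$ near $M$.

\smallskip\noindent\emph{Step 4: Interior bubbles.}
In the interior of $W$ we have $\mu=\nu/2$, with total mass at most $8\pi^2\kappa$. By~\eqref{E.quant} and (A4), an atom can only occur at a singular point $x$ with $\kappa|G_x|=1$, and it must then have mass $8\pi^2\kappa$. In that case $F_n\to0$ in $L^2$ away from $x$, and $\cs(A_n)\to0$, so that $A_n\to0$. By (U1), Step~3 and (U2), on the complement of a small ball around $x$ the connections converge modulo gauge to a flat connection with trivial holonomy on $M$. This is excluded by (A4). So there are no atoms, and (U1) and Step~3 show that $F_n$ is bounded in $L^4(W)$.

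\smallskip\noindent\emph{Step 5: Convergence in $\cB$.}
By (U2), there are gauge transformations $\gamma_n$ such that $\gamma_n^*\bA_n$ converges weakly in $W^{1,4}$. Thus it converges in $L^8(W)$, and its boundary values converge in $L^8(M)$. As $A_n$ also converges in $L^8(M)$, we may assume that $\gamma_n|_M$ converges in $W^{1,8}(M)\subset C^0(M)$. For a large fixed $n_0$, extend $h_n:=(\gamma_n^{-1}\gamma_{n_0})|_M$ to $W$ as $\exp(\chi(t)\log h_n)$. Replacing $\gamma_n$ by $\gamma_nh_n\gamma_{n_0}^{-1}$, we obtain $W^{1,8}$ gauge transformations that are the identity over $M$, and such that $\gamma_n^*\bA_n$ converges in $L^8$ to some $\bA_\infty$.

The operator $d_{\bA_\infty}^*d_{\bA_\infty}:W_0^{1,8}\to W^{-1,8}$ is an injective compact perturbation of the Dirichlet Laplacian, so it is invertible. We apply the implicit function theorem to the equation $d_{\bA'}^*(\gamma^*\bA-\bA')=0$, with $\gamma|_M=1$ and with $\bA,\bA'$ near $\bA_\infty$ in $L^8$. Choosing $\bA'$ smooth, we may assume that
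\[
\gamma_n^*\bA_n=\bA'+a_n\,,\qquad d_{\bA'}^*a_n=0\,,\qquad\|a_n\|_8\leq C\,.
\]
Each $\gamma_n\in W^{1,8}$ solves a subcritical semilinear Dirichlet problem, so elliptic regularity gives $\gamma_n\in\cG_0$.

Now $d_{\bA'}^+a_n=-F_{\bA'}^+-(a_n\wedge a_n)^+$ and $\pi^-A_n=D^{-1}\pi^-u(A_n)$. Lemma~\ref{L.lin} gives
\[
\|a_n\|_{H^{k+1}}\leq C\big(1+\|a_n\wedge a_n\|_{H^k}+\|u(A_n)\|_{H^{k-1/2}}\big)\,,\qquad k=1,2,3\,.
\]
For $k=1$, the last term is bounded by Step~3, and $\|a_n\wedge a_n\|_{H^1}\leq C\|a_n\|_{W^{1,8/3}}$ is absorbed by interpolation. For $k=2$, the terms are at most $C(1+\|a_n\|_{W^{2,8/3}})$ and $C(1+\|A_n\|_{H^2})$, and are absorbed in the same way. For $k=3$, they are bounded because $H^3(W)$ and $H^{5/2}(M)$ are algebras of continuous functions. Hence $a_n$ is bounded in $H^4$, and a subsequence converges in $H^3$ to a point of $\cM$.
\end{proof}

\section{Spherical space forms and homology spheres}\label{S.app}

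It remains to produce admissible pairs. Following~\cite{FS2}, we use the disk bundles associated with Seifert fibrations.

\subsection{Disk bundles}

Let $\Sigma$ be a Riemann sphere with cone points of orders $a_i$. Let $N\to\Sigma$ be a holomorphic orbifold line bundle of degree $-\ell<0$ whose circle bundle $M$ is a manifold. Then $b_1(M)=0$, and $M$ bounds the disk bundle $W$, whose singular points have cyclic groups of orders $a_i$. Let $L:=\cO(m\Sigma)$ with $m\geq1$, trivialized away from the zero section $\Sigma$ by its canonical section. We write $\chi$ for the holomorphic Euler characteristic.

\begin{lemma}\label{L.disk}
The map $\pi_1(M)\to\pi_1(W^\circ)$ is onto, (A1) and (A2) hold, $\kappa=m^2\ell/4$, and
\[
\iota(e)=\sum_{j=0}^{m-1}\chi(\Sigma,N^{-j})-\sum_{j=1}^m\chi(\Sigma,N^j)\,.
\]
\end{lemma}

\begin{proof}
Loops in $W^\circ$ can be pushed off $\Sigma$, and $W\setminus\Sigma$ retracts onto $M$. This gives the first claim. By the Thom isomorphism, $\Lambda\cong\ZZ$ is generated by $c_1(\cO(\Sigma))$, whose square is $-\ell$. This gives (A1), (A2) and the value of $\kappa$.

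We compute $\iota(e)$ on the projective completion of $N$. On a complex surface, the complexification of $d^+\oplus d^*$ has the symbol of the sum of $\bar\partial^*\oplus\bar\partial:\Omega^{0,1}\to\Omega^0\oplus\Omega^{0,2}$ and its conjugate. Therefore
\[
\iota(e)=2\chi(\cO)-\chi(\cO(m\Sigma))-\chi(\cO(-m\Sigma))\,.
\]
The formula follows from the sequences $0\to\cO((j-1)\Sigma)\to\cO(j\Sigma)\to N^j\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T.main}}

(i) We show that $M$ bounds an admissible pair with $\kappa=1/|\Gamma|$. The statement then follows from Theorem~\ref{T.gen}, the equality case of~\eqref{E.lift}, and the fact that isomorphic finite subgroups of $\SU(2)$ are conjugate.

If $|\Gamma|$ is even, then $-1\in\Gamma$. Let $\bar\Gamma:=\Gamma/\{\pm1\}$, and take
\[
\Sigma=\CC P^1/\bar\Gamma\,,\qquad N=\cO(-2)/\bar\Gamma\,,\qquad m=1\,.
\]
The circle bundle of $N$ is $\SS^3/\Gamma$ with its standard orientation. Here $N$ is the canonical bundle of $\Sigma$, so $\chi(N)=-1$ and $\iota(e)=2$. Moreover $\ell=2/|\bar\Gamma|$, so $\kappa=1/|\Gamma|$. Since $a_i\leq|\Gamma|/2$, (A4) holds with strict inequalities.

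If $|\Gamma|=p$ is odd, then $\Gamma$ is cyclic and acts effectively on $\CC P^1$. Take
\[
\Sigma=\CC P^1/\Gamma\,,\qquad N=\cO(-1)/\Gamma\,,\qquad m=2\,.
\]
Then $\ell=\kappa=1/p$. Taking $\Gamma$-invariants in the cohomology of $\CC P^1$, we find $\chi(N^{-1})=\chi(N)=0$ and $\chi(N^2)=-1$. So again $\iota(e)=2$.

In this case there are two singular points $x,x'$, both with $\kappa|G_x|=1$. Suppose that $E$ had a flat connection over $W\setminus\{x\}$ with trivial holonomy on $M$. By Lemma~\ref{L.disk} it would have a parallel frame over $W^\circ$, so $G_{x'}$ would act trivially on the fiber $E_{x'}$. But $G_{x'}\cong\ZZ_p$ acts on $L_{x'}=N_{x'}^2$ by the square of a faithful character, which is nontrivial. The roles of $x$ and $x'$ are symmetric, so (A4) holds.

\smallskip
(ii) By~\eqref{E.lift}, we may assume that $Y(M,[\gcan])=Y_\Gamma$. As $Y_\Gamma<Y_0$, Proposition~\ref{P.cc} shows that minimizing sequences of exact $2$-forms of unit helicity subconverge in $L^{3/2}$. By Theorem~\ref{T.WZ}, any limit lifts to $\Phi^*d\theta$, with $\theta$ a Hopf form and $\Phi$ conformal. The conformal factor of $\Phi$ is proportional to $(1-a\cdot x)^{-1}$ for some $a\in\RR^4$, and it is $\Gamma$-invariant. Since $\Gamma$ acts freely, $a=0$. So the limit is the differential of an invariant Hopf form.

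Since $\Gamma\not\subset\SU(2)$, it acts on the space of Hopf forms by a nontrivial group of rotations. Hence the invariant ones are the multiples of a single unit form $\theta$. Let $\xi$ be the dual vector field, and set $g_t:=\gcan+t\,\theta\otimes\theta$. For every $2$-form $\omega$,
\[
|\omega|_{g_t}^{3/2}\,dV_{g_t}=|\omega|^{3/2}\Big(1+\frac t2-\frac{3t}4\,\frac{|i_\xi\omega|^2}{|\omega|^2}+O(t^2)\Big)\,dV_{\gcan}\,,
\]
with a uniform error.

Suppose that $Y(M,[g_t])\leq Y_\Gamma$ along a sequence $t\searrow0$. Choose exact real $2$-forms $\omega_t$ of unit helicity with $\|\omega_t\|_{L^{3/2}(g_t)}^2\leq Y_\Gamma+t^2$. They form a minimizing sequence for $\gcan$, so they subconverge to a multiple of $d\theta$. As $i_\xi d\theta=0$, the expansion gives $\|\omega_t\|_{L^{3/2}(g_t)}^2\geq(1+t/2)Y_\Gamma$ for small $t$, a contradiction. Thus $Y(M,[g_t])>Y_\Gamma$ for all small $t>0$. \qed

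\subsection{Proof of Theorem~\ref{T.hom}}

(i) Let $r:=pqk-1$. The Brieskorn sphere $\Sigma(p,q,r)$ is the circle bundle of a line bundle $N$ of degree $-1/(pqr)$ over the sphere with cone points of orders $p,q,r$. Choose $0<c_1<p$ and $0<c_2<q$ with $c_1q+c_2p=pq+1$. Then
\[
-\frac1{pqr}=-2+\frac{c_1}p+\frac{c_2}q+\frac{r-k}r\,.
\]
So the sheaf of holomorphic sections of $N$ is $\cO(-2)$ on $\CC P^1$, and $\chi(N)=-1$. For $m=1$, Lemma~\ref{L.disk} gives $\iota(e)=2$, in agreement with~\cite{FS2}, and $\kappa=1/(4pqr)$. Condition (A4) holds with strict inequalities.

Now attach to $W$ a homology cobordism from $\Sigma(p,q,r)$ to $M$, and extend $L$ trivially. By excision, this does not change $H_1(W^\circ,\partial W;\ZZ)$, the lattice $\Lambda$ or the index $\iota(e)$. The local groups are also unchanged. So $M$ bounds an admissible pair with the same $\kappa$, and Theorem~\ref{T.gen} applies.

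\smallskip
(ii) Let $e$ be a class of square $-2$ in the summand $-E_8$. Then $\iota(e)=2$ and $\kappa=\frac12$. If $e$ were a sum of two nonzero orthogonal classes, both would have square $-1$. As $E_8$ is even, both would lie in the orthogonal complement of the summand, which is absurd. The pair is therefore admissible, and Theorem~\ref{T.gen} gives $\sigma(M)^3\leq8\pi^2$. \qed

\end{document}
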